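\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}[assumption]{Definition}
\newtheorem{remark}[assumption]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[assumption]{Proposition}
\newtheorem{lemma}[assumption]{Lemma}
\newtheorem{theorem}[assumption]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\kn}[1]{|\!|\!|#1|\!|\!|}

\title{A polynomial-time approximation algorithm for high-dimensional\\
drift control and queueing network control}
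\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the minimization of long-run average holding cost in two models: drift or singular
control of a Brownian motion in the nonnegative orthant, and scheduling of an open Markovian
multiclass queueing network with flexible or shared servers. We prove that a policy whose cost is
within a factor $O(\log^2 N)$ of the optimum can be computed in polynomial time. Here $N$ bounds the
size of the model and the spread of its holding costs and noise intensities. It depends neither on
how close the system is to capacity nor on any bound on the controlled drift. For general queueing
networks the guarantee contains an additive term that does not depend on the load. This term is not
needed when routing degrees are bounded and class utilizations are bounded below. The policy is
affine in the recent noise. The main step of the proof regresses an optimal policy on the noise that
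drives it, and shows that the resulting linear response becomes feasible once it is slowed down by a
factor $O(\log^2 N)$.
\end{abstract}

\section{Introduction}

Much of the interest in drift and singular control on the nonnegative orthant comes from queueing
theory, where these problems describe controlled networks in heavy traffic \cite{H88,H00}. The
underlying question is how to schedule a large network so that its holding cost is close to the
minimum. Dynamic programming needs a number of states that is exponential in the number $d$ of
buffers, and passing to a Brownian approximation does not by itself remove this difficulty. Neural
network methods now produce good policies in dimension $50$ or more \cite{AHS25,AHS24,AGHS26}, but
they come without worst-case guarantees.

A complexity guarantee was obtained by Zhong \cite{Z25}. His multilevel Picard scheme evaluates the
value function of a finite-horizon drift control problem in the orthant to accuracy $\varepsilon$,
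at a cost polynomial in $d$ and $1/\varepsilon$. The result requires the Lipschitz constants of the
Hamiltonian in the $d$ gradient coordinates to have a bounded sum, and its constant grows faster
than exponentially in that sum and in the horizon. When every server has a decision to make, the sum
is of order $d$. This is already so for the open chain on which the scheme is tested. Singular
controls, steady-state costs and the queueing network itself lie outside the result.

In this paper we ask instead for a multiplicative guarantee on the cost of a policy, and we obtain
one in all of these settings. Let $V$ be the optimal long-run average holding cost, and let $N$ be
the size parameter of Assumption \ref{as:N}. Our contributions are as follows.
\begin{itemize}
\item[(i)] For Brownian control in the orthant, with an arbitrary control matrix and an arbitrary
polyhedral action set, bounded or not, we compute in polynomial time a control of cost
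$O(\log^2 N)\,V$ (Theorem \ref{thm:main}(i)).
\item[(ii)] For open Markovian multiclass networks, including re-entrant lines, parallel server
systems and bandwidth-sharing networks, we compute in polynomial time a policy of cost
$O(\log^2N)(V+\Gamma)$. The bound holds at every subcritical load, and $\Gamma$ is an explicit
constant that does not depend on the load (Theorem \ref{thm:main}(ii)).
\item[(iii)] If routing degrees are bounded and each class uses at least a fixed fraction of the
largest service rate available to it, we obtain the cost $O(\log^2N)\,V$ at every subcritical load
(Theorem \ref{thm:main}(iii)).
\end{itemize}
To our knowledge, no polynomial-time algorithm with a ratio smaller than a power of the problem size
was known for any of these three classes.

The result has clear limits. Costs are linear, and the factor is $O(\log^2N)$ rather than
$1+\varepsilon$. The absolute constants and the degree of the polynomial are large, and we have not
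tried to reduce them. The theorem is a statement about complexity, and we make no claim about
numerical performance.

\subsection{Notation}
Inequalities, absolute values and positive parts of vectors are taken componentwise. We write $\one$
for the vector of ones, $e_j$ for the $j$th unit vector, $\ind\{\cdot\}$ for an indicator, and
$\|x\|_1=\sum_j|x_j|$. For a scalar random variable, $\|\xi\|_2=(\E\xi^2)^{1/2}$. The letter $C$
denotes an absolute constant that may change from line to line.

\subsection{Solution Approach Overview}
Suppose that the activity rates are a constant plus a linear filter of the past noise. Then every
quantity that has to stay nonnegative, be it a buffer content, an activity rate or the unused
capacity of a server, is also a constant plus a linear filter of the noise. Let $L$ be a large
multiple of $\log N$. If each constant is at least of order $\sqrt L$ times the corresponding
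standard deviation, constraints are violated so rarely that the violations cost almost nothing. The
best policy of this kind solves a convex program. The difficulty is to show that it can compete with
an optimal policy, which is usually far from linear. We use two observations.

First, take any nonanticipating policy and regress each of the nonnegative quantities above on the
past noise. Since the state equation is linear, the regression coefficients satisfy it too, and so
they define a linear policy. Moreover, a nonnegative random variable cannot be strongly correlated
with a sub-Gaussian one. After a truncation, the standard deviation of its linear part is at most
$O(\sqrt L)$ times its mean. The linear policy therefore misses the required safety margins by a
factor of at most $O(L)$.

Second, that factor can be recovered by reacting more slowly. If time is stretched by a factor $q$,
then the noise in a period grows by $\sqrt q$, while the capacity available in a period grows by
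$q$. Taking $q$ of order $L^2$ restores every margin and multiplies the buffer contents by $O(L^2)$.

In a queueing network the noise is not Gaussian, and its timing is partly chosen by the policy,
because a class produces service noise only while it is being served. We therefore regress on the
noise accumulated over windows of time, and we stop each window once it has collected its nominal
variance. Flow balance shows that, on average, a window collects a constant fraction of that variance.

\subsection{Organization}
Section \ref{sec:lit} discusses earlier work. Section \ref{sec:model} defines the two models, and
Section \ref{sec:tech} states four preliminary lemmas, which are proved in the Appendix.
Section \ref{sec:scheme} presents the scheme and the main theorem, and reduces the theorem to two
propositions. These are proved in Sections \ref{sec:upper} and \ref{sec:lower}.
Section \ref{sec:concl} lists open questions.

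\section{Literature Review}\label{sec:lit}
Three lines of research bear on our result.

\paragraph{Control of queueing networks.}
Exact optimal control of closed networks is EXP-complete \cite{PT99}. MaxWeight policies achieve
maximal throughput \cite{TE92}. Asymptotic optimality for holding costs or workload is known under
complete resource pooling, where the limiting problem is one-dimensional \cite{BW01,S04,AK05,DL08}.
Optimal queue-size scaling is known for particular systems, such as input-queued switches
\cite{SWZ14,MS16}. For a broad class of networks, optimal discounted costs converge to the value of
the Brownian control problem \cite{BG12}, but this does not say how to solve that problem. The
linear programming bounds of \cite{BPT94,KK94} are the closest precursors of our comparison between
an optimal policy and a convex program. They apply to general multiclass networks, but they are
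known to be nearly attained only in special cases; see, e.g., \cite{GN01}.

\paragraph{High-dimensional stochastic control.}
Brownian control problems have explicit solutions under structural conditions such as those of
\cite{PW16}. Multilevel Picard schemes have polynomial complexity when the Hamiltonian has a
dimension-free Lipschitz constant in the maximum norm \cite{HJK22,Z25}, and they can fail without
this condition \cite{HN25}. Recursive gradient methods for multistage stochastic programs give
additive guarantees, at a cost that is exponential in a power of the inverse accuracy \cite{CCG25}.

\paragraph{Affine policies.}
Linear rules that trade the variance of production against the variance of inventory are classical
\cite{GKH98}. The convexity of policies that are affine in past disturbances is central to
\cite{BGGN04,GKM06,KWG11}. Approximation ratios for such policies are known mainly in robust
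optimization; \cite{EG21} gives a nearly logarithmic ratio for two-stage problems with budgeted
uncertainty. We borrow the idea that one can pass to the linear part of a function at a logarithmic
price from the level-one inequality of Fourier analysis \cite{OD14} and from Pisier's bound on the
$K$-convexity constant \cite{P89}. Periodic review with safety margins follows \cite{H96}, and our
treatment of rare violations uses Kingman's drift argument \cite{K62}.

\section{Problem Description}\label{sec:model}
Both models have $d$ buffers and $K$ activities. The action set is a nonempty polyhedron
$\cA=\{a\in\R^K: Ha\le b\}$, where the rows of $Ha\le b$ include the constraints $-a_k\le0$. The
buffer contents $Z$ and the cumulative control $U$ satisfy
\begin{equation}\label{eq:state}
Z(t)=\gamma t+GU(t)+DM(t)+Y(t)\ge0,\qquad U(t)-U(s)\in(t-s)\cA\quad(0\le s<t).
\end{equation}
The noise $M=(M_c)$ is a finite family of orthogonal martingales with respect to a filtration
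$(\cF_t)$, and we call its indices \emph{channels}. Channel $c$ has predictable variation
$\Lambda_c$, a nominal intensity $\nu_c>0$, and a direction $D_c$, which is the $c$th column of $D$.
All processes are adapted, are right-continuous with left limits, and start at zero. Policies may be
randomized. Given holding costs $h>0$, the cost of a policy and the optimal cost are
\[
J=\limsup_{t\to\infty}\frac1t\int_0^t\E\,h^\top Z(s)\,ds,\qquad V=\inf J.
\]

\paragraph{The Brownian model.}
Here $M$ is a standard $d$-dimensional Brownian motion, $D=\sigma$, $\nu_c=1$ and $\Lambda_c(t)=t$.
The vector $\gamma$ and the matrix $G$ are arbitrary. The controller chooses $U$ and a nondecreasing
process $Y$. A bounded $\cA$ gives a drift control problem, and a cone gives a singular control
problem. The dynamics and running costs of the test problems in \cite{Z25}, and of their workload
formulation, are special cases. Oblique pushing that may be applied at any time is represented by
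further columns of $G$.

We adopt the convention that the activities include, for each $j$, one with column $e_j$ and no
constraint other than nonnegativity. Using it is the same as increasing $Y_j$. The convention does
not change $V$, and it allows every admissible control to be written with $Y=0$.

\paragraph{The queueing model.}
Jobs arrive at buffer $j$ according to a Poisson process of rate $\lambda_j\ge0$. Activity $k$ serves
one buffer $j(k)$, at rate $\mu_k$ per unit of effort, and $\cA=\{a\ge0:Aa\le\one\}$ is bounded, with
$A\ge0$. Under the action $a$, buffer $j$ completes services at the exponential rate
$r_j(a)=\sum_{k:\,j(k)=j}\mu_ka_k$. A completed job moves to buffer $j'\ne j$ with probability
$P_{jj'}$, and it leaves with the remaining probability $P_{j0}$. A policy is a predictable process
$a(t)\in\cA$ that gives no effort to empty buffers. Thus service is preemptive, and the rates of
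activities that serve the same buffer add up.

We assume that the $d\times d$ matrix $P$ has spectral radius less than one. Put $R=I-P^\top$, so
that $R^{-1}\ge0$, and assume that the throughputs $\theta=R^{-1}\lambda$ are positive. The channels
are the possible job movements $c=(j,j')$, where $0$ stands for the outside and $e_0=0$:
\[
D_{(j,j')}=e_{j'}-e_j,\qquad \nu_{(0,j)}=\lambda_j,\qquad \nu_{(j,j')}=\theta_jP_{jj'}\quad(j\ge1).
\]
Only movements with $\nu_c>0$ are included. Let $\Lambda_c$ be the compensator of the number of
movements of type $c$, and let $M_c$ be the compensated count. Then \eqref{eq:state} holds with
$\gamma=\lambda$, $Ga=-Rr(a)$, $U(t)=\int_0^ta(s)\,ds$ and $Y=0$. It can be rewritten as the flow
balance equation
\begin{equation}\label{eq:flow}
\int_s^tr(a(s'))\,ds'=\theta(t-s)+R^{-1}\bigl[Z(s)-Z(t)+D(M(t)-M(s))\bigr].
\end{equation}
Let $g$ be the largest number of channels that touch one buffer, and define
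\[
\ell=\max_j\frac{((I-P)^{-1}h)_j}{h_j},\qquad
\Gamma=(\ell+g)\|h\|_1,\qquad
\kappa=\max_j\max_{a\in\cA}\frac{r_j(a)}{\theta_j}.
\]
With equal holding costs, $\ell$ is the largest expected number of services that a job still needs.
If every job is served once, as in parallel server systems and bandwidth-sharing networks, then
$\ell=1$ and $g=2$. In a conventional multiclass network, $1/\kappa$ is the smallest utilization of
a class.

We make two standing assumptions.

\begin{assumption}[Stability]\label{as:eta}
The spare capacity $\eta=\sup\{\eta':\gamma+Ga\le-\eta'\one\text{ for some }a\in\cA\}$ is positive and
finite.
\end{assumption}
The supremum is a linear program, and we let $a^0$ attain it. In the queueing model the assumption
says exactly that the network is subcritical, and it gives $r(a^0)\ge\theta$.

\begin{assumption}[Size]\label{as:N}
The integer $N\ge2$ is at least $d$, $K$, the number of rows of $H$ and the number of channels, and
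$1/N\le h_j\le1$ for all $j$. In the Brownian model, $\sigma\sigma^\top$ has diagonal entries at most
$1$ and eigenvalues at least $1/N$. In the queueing model, $\|\lambda\|_1+\|r(a)\|_1\le1$ for all
$a\in\cA$, $\nu_c\ge1/N$ for all $c$, and $\ell\le N$.
\end{assumption}
The upper bounds by $1$ only fix the units. There is no lower bound on $\eta$, so $N$ stays bounded as
a given network approaches heavy traffic. In the Brownian model, $N$ does not involve the entries of
$\gamma$, $G$, $H$ or $b$. In the queueing model we have $\eta\le1$, $\sum_c\nu_c\le1$,
$\theta_j\ge1/N$ and $1\le\kappa\le N$.

\section{Technical Preliminaries}\label{sec:tech}
Assumption \ref{as:N} remains true when $N$ is increased. From now on we therefore take $N$ to exceed
a sufficiently large absolute constant, which affects only the constant in the main theorem. Set
\begin{equation}\label{eq:par}
L=\lceil120\log N\rceil,\qquad n=N^{17},\qquad \Delta_0=\frac{1}{N^{12}\eta^{2}},\qquad
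\eta_0=\frac{\eta}{4N}.
\end{equation}
Let $\ind_Q$ equal $1$ in the queueing model and $0$ in the Brownian model. The lemmas of this
section are proved in Appendix \ref{app}.

\subsection{Martingale Tails}
\begin{definition}
A stochastic integral $\Theta=\sum_c\int_{t_0}^{t_1}\phi_c\,dM_c$ with predictable integrands is
\emph{$\beta$-tame} if, almost surely,
$L\sum_c\int_{t_0}^{t_1}\phi_c^2\,d\Lambda_c\le\beta^2$ and $\ind_Q\,L|\phi_c|\le\beta$ for all $c$.
\end{definition}

\begin{lemma}\label{lem:tame}
Let $\Theta$ be $\beta$-tame, and let $\Theta^*$ be the supremum of the absolute value of the running
integral. Then
\[
\pr(\Theta^*>2\beta\mid\cF_{t_0})\le2N^{-120},\qquad
\E\bigl[((\Theta^*-2\beta)^+)^2\mid\cF_{t_0}\bigr]^{1/2}\le N^{-60}\beta .
\]
Consequently, $|\E[\xi\Theta]|\le2\beta\,(\E|\xi|+N^{-60}\|\xi\|_2)$ for every square-integrable $\xi$.
\end{lemma}

\subsection{Plans and Reflection}
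A \emph{plan} is a bounded predictable process $a(t)\in\cA$ that need not respect the state
constraint. Its free process is $X(t)=\gamma t+G\int_0^ta(s)\,ds+DM(t)$. In the Brownian model we
execute a plan by reflecting each coordinate of $X$ at zero. In the queueing model we follow the plan
at all nonempty buffers. At an empty buffer $j$ we apply no effort, but we simulate fictitious
completions at rate $r_j(a(t))$, with destinations drawn from $P$. They move no jobs. When a plan is
executed, $M$ and $\Lambda$ refer to real and fictitious movements together.

\begin{lemma}\label{lem:plan}
Executing a plan gives an admissible policy, and $Z_j(t)\le\sup_{s\le t}(X_j(t)-X_j(s))$ for all $j$
and $t$.
\end{lemma}

\subsection{Bounds on the Optimal Cost}
\begin{lemma}\label{lem:crude}
We have $1/(2N^5\eta)\le V\le N/\eta$. In particular, $\|h\|_1\sqrt{\Delta_0}\le2V$. In the queueing
model, also $\|h\|_1\le\kappa V$.
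\end{lemma}

The next lemma replaces an optimal steady-state policy by a finite-horizon \emph{reference policy}
whose second moments are under control. Write $\omega_i=M(i\Delta_0)-M((i-1)\Delta_0)$.

\begin{lemma}\label{lem:ref}
There are square-integrable, $\cF_{i\Delta_0}$-measurable vectors $Z_i\ge0$ and $U_i\in\Delta_0\cA$,
$1\le i\le n$, such that, with $Z_0=0$ and $\bar Z=\frac1n\sum_{i=1}^n\E Z_i$,
\begin{gather}
Z_i=Z_{i-1}+\gamma\Delta_0+GU_i+D\omega_i,\label{eq:refdyn}\\
h^\top\bar Z\le2V,\qquad h^\top\E Z_n\le2V,\qquad
\bigl\|\max_iZ_{ij}\bigr\|_2\le N^{22}/\eta\quad\text{for all }j.\label{eq:refcost}
\end{gather}
In the queueing model, $Z_i=Z(i\Delta_0)$ and $U_i=U(i\Delta_0)-U((i-1)\Delta_0)$ for an admissible
policy.
\end{lemma}

\section{Affine Feedback Scheme}\label{sec:scheme}

\subsection{The Scheme}
The scheme has one parameter $\kappa_0$, which will be either $1$ or $\kappa$. Let
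\[
q=(200\kappa_0L)^2,\qquad \Delta=q\Delta_0 .
\]
A \emph{kernel} is an array $f=(f_c(s))$, indexed by channels $c$ and lags $s=0,\dots,n$. For a
scalar kernel, put
\[
|f|_2^2=\Delta_0\sum_{c,s}\nu_cf_c(s)^2,\qquad |f|_\infty=\max_{c,s}|f_c(s)|,\qquad
\kn f=\max\bigl\{2\sqrt{Lq}\,|f|_2,\ \ind_Q\,L|f|_\infty\bigr\}.
\]
Each coordinate of a vector-valued kernel is a scalar kernel. The \emph{planning program} has as
variables a vector $\bar a\in\cA$, an $\R^K$-valued kernel $u$, and $\R^d$-valued kernels $y$ and $z$.
It minimizes
\[
\Phi=\sum_jh_j\kn{z_j}
\]
subject to
\begin{gather}
\gamma+G\bar a\le-2\eta_0\one,\qquad\text{and, in the queueing model, }\ r(\bar a)\le2\theta,
\label{eq:P1}\\
z_c(s)=D_c+\sum_{s'=0}^{s}\bigl(Gu_c(s')+y_c(s')\bigr),\qquad z_c(n)=0
\qquad\text{for all }c,s,\label{eq:P2}\\
2\kn{(Hu)_k}\le\Delta\,(b-H\bar a)_k,\qquad 2\kn{y_j}\le\eta_0\Delta
\qquad\text{for all }k,j.\label{eq:P3}
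\end{gather}
The kernels $u$ and $z$ are the responses of the control and of the state to a unit shock in a
channel. The kernel $y$ is a residual, which is absorbed by the negative drift in \eqref{eq:P1}.

A feasible solution defines a plan that is reviewed at the times $i\Delta$, $i\ge0$. Let
$m(i)=M(i\Delta)-M((i-1)\Delta)$, with $M=0$ at negative times, and let
$f[i]=\sum_{c,s}f_c(s)\,m_c(i-s)$ be the output of a kernel $f$. On $(i\Delta,(i+1)\Delta]$ the plan is
\begin{equation}\label{eq:policy}
a(t)=\bar a+\frac{u[i]}{\Delta}\,\ind\{E_i\},\qquad
E_i=\bigl\{\,|Hu[i]|\le\Delta(b-H\bar a)\,\bigr\}.
\end{equation}
Then $a(t)\in\cA$. Since $H$ contains the nonnegativity constraints, also $a(t)\le2\bar a$. The
\emph{affine policy} is the execution of this plan.

\subsection{Complexity Bounds}
\begin{theorem}\label{thm:main}
Suppose that Assumptions \ref{as:eta} and \ref{as:N} hold and that the data are rational. In time
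polynomial in $N$ and in the bit length of the data, one can compute an affine policy and a number
$\bar J$ such that the cost $J$ of the policy satisfies
\[
V\le J\le\bar J\le C(\log N)^2\,\cV ,
\]
where $C$ is an absolute constant and
\begin{itemize}
\item[(i)] $\cV=V$ in the Brownian model, with $\kappa_0=1$;
\item[(ii)] $\cV=V+\Gamma$ in the queueing model, with $\kappa_0=1$;
\item[(iii)] $\cV=\kappa^2\sqrt g\,V$ in the queueing model, with $\kappa_0=\kappa$.
\end{itemize}
\end{theorem}

\begin{remark}
(a) The comparison is with all nonanticipating policies. In cases (i) and (iii), $\bar J$ also
determines the optimal cost up to the stated factor.

(b) If every job is served once, then $\Gamma$ is the cost of holding three jobs in each buffer. For
any network, Lemma \ref{lem:crude} gives $\Gamma\le2N^2\le V$ as soon as $\eta\le1/(4N^7)$, so (ii) is
purely multiplicative in heavy traffic.

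(c) For the open chain of \cite{Z25} with holding costs of bounded ratio, the factor is
$O(\log^2d)$. This holds for the Brownian problem with any drift bound, finite or infinite. By (iii),
it also holds for the queueing system at every load in $[1/2,1)$.
\end{remark}

The theorem follows from two propositions. Let $\beta_0=\sqrt{L\Delta}+\eta_0\Delta+\ind_Q\,L$.

\begin{proposition}\label{prop:upper}
If a feasible solution of the planning program has objective $\Phi\le N^6/\eta$, then its affine
policy satisfies $J\le23(\Phi+\beta_0\|h\|_1)$.
\end{proposition}

\begin{proposition}\label{prop:lower}
In each of the cases (i)--(iii), the planning program has a feasible solution with $\Phi\le CL^2\cV$.
This solution satisfies \eqref{eq:P3} even with both factors $2$ replaced by $3$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For any fixed $\varepsilon>0$, the Euclidean norm on $\R^k$ is approximated within a factor
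$1+\varepsilon$ by a function whose epigraph is the projection of a polyhedral cone with $O(k)$
variables and inequalities \cite{BN01}. The coefficients can be taken rational \cite{Ko21}. After
rounding the weights in $|\cdot|_2$, we can therefore replace $\kn\cdot$ by such a function lying
between $\kn\cdot$ and $\frac32\kn\cdot$. The planning program becomes a rational linear program with
$N^{O(1)}$ variables and constraints, which we solve in polynomial time. By
Proposition \ref{prop:lower} this linear program is feasible. Its optimal solution is feasible for the
planning program and has $\Phi\le CL^2\cV$.

Lemma \ref{lem:crude} gives $\cV\le N^4/\eta$, so $\Phi\le N^6/\eta$ and
Proposition \ref{prop:upper} applies. Let $\bar J$ be the bound in that proposition, rounded up by a
factor of at most two. By Lemma \ref{lem:crude} again,
\[
\beta_0\|h\|_1\le2\sqrt{Lq}\,V+qV+\ind_Q\,L\|h\|_1\le CL^2\cV,
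\]
because $\|h\|_1\le\min\{\Gamma,\kappa V\}$ in the queueing model.
\end{proof}

\section{Performance of Affine Policies}\label{sec:upper}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Fix a buffer $j$ and let $\beta=\kn{z_j}+\beta_0$. It suffices to show that the long-run average of
$\E Z_j(t)$ is at most $23\beta$. Note that $\beta\le N^8/\eta$, since $\kn{z_j}\le N\Phi$.

\emph{Step 1: decomposition of the free process.} Constraint \eqref{eq:P2} gives
\begin{equation}\label{eq:filter}
z[i]-z[i-1]=Dm(i)+Gu[i]+y[i].
\end{equation}
For $t=(i+\alpha)\Delta$ with $0\le\alpha\le1$, define
\[
\zeta(t)=(1-\alpha)\bigl(z[i-1]+Dm(i)\bigr)+\alpha z[i]+D\bigl(M(t)-M(i\Delta)\bigr).
\]
The two definitions at a review time agree. By \eqref{eq:policy} and \eqref{eq:filter}, $X-\zeta$ is
continuous and piecewise linear, and on $(i\Delta,(i+1)\Delta)$ its slope is
\begin{equation}\label{eq:slope}
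\gamma+G\bar a-\frac{y[i]}{\Delta}-\frac{Gu[i]}{\Delta}\,\ind\{E_i^c\}.
\end{equation}
Let
\[
\chi_i=|z_j[i-1]|+|z_j[i]|+|y_j[i]|+|(Dm(i))_j|
+\sup_{i\Delta\le t\le(i+1)\Delta}\bigl|(D(M(t)-M(i\Delta)))_j\bigr|.
\]
Then $|\zeta_j|\le\chi_i$ on $[i\Delta,(i+1)\Delta]$, and $|(Gu[i])_j|\le\chi_i$ by \eqref{eq:filter}.
We collect all rare contributions in
\[
\varepsilon_i=2(\chi_i-10\beta)^++\chi_i\ind\{E_i^c\}+(|y_j[i]|-\eta_0\Delta)^+ .
\]
Let $s\le t$ lie in the periods that begin at $i'\Delta$ and $i\Delta$. Then $t-s\ge(i-i'-1)\Delta$, so
\eqref{eq:P1} and \eqref{eq:slope} give
\begin{equation}\label{eq:incr}
X_j(t)-X_j(s)\le20\beta+2\eta_0\Delta+\sum_{k=i'}^{i}(\varepsilon_k-\eta_0\Delta).
\end{equation}

\emph{Step 2: the rare contributions are small.} Under the plan we have $d\Lambda_c\le4\nu_c\,dt$. In
the queueing model this follows from $a(t)\le2\bar a$ and \eqref{eq:P1}. Hence $f[i]$ is $\kn f$-tame
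for every scalar kernel $f$. The martingale $(DM)_j$ has variation at most $\Delta$ per period, and its
jumps have size at most $\ind_Q$. So each of the five terms of $\chi_i$ comes from a $\beta$-tame
integral, and all of these integrals begin at or after time $(i-n-2)\Delta$.

Let $\|\cdot\|_{2,i}$ be the conditional $L^2$ norm given $\cF_{(i-n-2)\Delta}$, where $\cF_t=\cF_0$ for
$t<0$. Lemma \ref{lem:tame} and \eqref{eq:P3} give
\[
\|(\chi_i-10\beta)^+\|_{2,i}\le5N^{-60}\beta,\quad
\|\ind\{E_i^c\}\|_{2,i}\le\sqrt{2N}\,N^{-60},\quad
\|(|y_j[i]|-\eta_0\Delta)^+\|_{2,i}\le N^{-60}\beta .
\]
Using $\chi_i\le10\beta+(\chi_i-10\beta)^+$, we obtain
$\|\varepsilon_i\|_{2,i}\le\delta:=32\sqrt N\,N^{-60}\beta$. Since $\beta\le N^8/\eta$ and
$\eta_0\Delta\ge1/(4N^{13}\eta)$, we have $2\delta\le\eta_0\Delta$.

\emph{Step 3: they do not accumulate.} Let $\Upsilon_i=0$ for $i<0$, and
$\Upsilon_i=(\Upsilon_{i-n-3}+\varepsilon_i-2\delta)^+$ for $i\ge0$. The variable $\Upsilon_{i-n-3}$ is
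$\cF_{(i-n-2)\Delta}$-measurable, so
\[
\E\Upsilon_i^2\le\E\Upsilon_{i-n-3}^2-2\delta\,\E\Upsilon_{i-n-3}+5\delta^2 .
\]
Summing over $i$ shows that the long-run average of $\E\Upsilon_i$ is at most $5\delta/2$. Now split
the sum in \eqref{eq:incr} into residue classes modulo $n+3$. Whatever $i'$ is, the sum is at most
$\Upsilon_i+\Upsilon_{i-1}+\dots+\Upsilon_{i-n-2}$. By Lemma \ref{lem:plan}, the long-run average of
$\E Z_j(t)$ is at most $22\beta+\frac52(n+3)\delta\le23\beta$.
\end{proof}

\section{Linear Response of an Optimal Policy}\label{sec:lower}
This section proves Proposition \ref{prop:lower}. Throughout, $M$, $\Lambda$, $Z_i$ and $U_i$ belong to
the reference policy of Lemma \ref{lem:ref}, and period $i$ is $((i-1)\Delta_0,i\Delta_0]$.

\subsection{Test Martingales}
For each channel we will choose an integer $w_c$. Let $v_c=\nu_cw_c\Delta_0$ be the nominal variance
of $w_c$ periods. For $1\le i\le n-w_c+1$, define the window
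$\cI_{c,i}=((i-1)\Delta_0,(i-1+w_c)\Delta_0]$ and
\[
\phi_{c,i}(t)=\ind\bigl\{t\in\cI_{c,i},\ \Lambda_c(t)-\Lambda_c((i-1)\Delta_0)\le v_c\bigr\},\qquad
\psi_{c,i}=\int\phi_{c,i}\,dM_c .
\]
For all other $i$, set $\phi_{c,i}=0$ and $\psi_{c,i}=0$. We write $\Lambda_c(\cI)$ and $M(\cI)$ for
increments over an interval $\cI$. Since $\Lambda_c$ is continuous,
$\int\phi_{c,i}\,d\Lambda_c=\min\{\Lambda_c(\cI_{c,i}),v_c\}$. Let
\[
S_c=\sum_{i=1}^{n-w_c+1}\E\min\{\Lambda_c(\cI_{c,i}),v_c\}.
\]

\begin{lemma}\label{lem:windows}
In each of the cases (i)--(iii), there are integers $1\le w_c\le n/2$ such that
\[
v_c\ge\ind_Q\,L,\qquad S_c\ge\frac{nv_c}{4\kappa_0},\qquad
\kappa_0\sum_jh_j\Bigl(\sum_cD_{jc}^2v_c\Bigr)^{1/2}\le C\sqrt L\,\cV .
\]
\end{lemma}

\begin{proof}
\emph{Case (i).} Take $w_c=1$. Then $S_c=nv_c$, and the last sum is at most
$\|h\|_1\sqrt{\Delta_0}\le2V$.

For the queueing model, let $x=R^{-1}\bar Z$. The definition of $\ell$ and \eqref{eq:refcost} give
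$h^\top x\le2\ell V$, and hence $x_j\le2N^3/\eta$. The same bounds hold for $R^{-1}\E Z_n$. Taking
expectations in \eqref{eq:flow} therefore yields
\begin{equation}\label{eq:meanflow}
\nu_cn\Delta_0-2N^3/\eta\le\E\Lambda_c(n\Delta_0)\le\nu_cn\Delta_0 .
\end{equation}

\emph{Case (ii).} Let $w_c$ be the smallest integer for which $v_c\ge L$ if $c$ is an arrival channel,
and for which
\[
v_c\ge L+P_{jj'}(8x_j+128\ell)\qquad\text{if }c=(j,j')\text{ with }j\ge1 .
\]
Then $w_c\Delta_0\le\Delta_0+17N^4/\eta\le n\Delta_0/2$, because $n\Delta_0=N^5/\eta^2$ and $\eta\le1$.
Arrival channels have deterministic compensators, so for them $S_c\ge nv_c/2$.

Let $c=(j,j')$ with $j\ge1$. Put $f=(I-P)^{-1}e_j$, so that $f^\top$ is the $j$th row of $R^{-1}$ and
$f_j\le\ell$. The nominal flow into each buffer $k$, and the nominal flow out of it, both equal
$\theta_k$. Hence
\begin{equation}\label{eq:dirichlet}
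\sum_{c'}\nu_{c'}(f^\top D_{c'})^2=2\sum_k\theta_kf_k\,(f-Pf)_k=2\theta_jf_j\le2\ell\theta_j .
\end{equation}
Write $T=\theta_jw_c\Delta_0$, so that $v_c=P_{jj'}T$ and $T\ge8x_j+128\ell$. By \eqref{eq:flow},
\[
\bigl(v_c-\Lambda_c(\cI_{c,i})\bigr)^+\le P_{jj'}\bigl(f^\top Z_{i-1+w_c}+|f^\top DM(\cI_{c,i})|\bigr).
\]
The expectations of $f^\top Z_{i-1+w_c}$ sum over $i$ to at most $nx_j$. Each time lies in at most
$w_c$ windows, so \eqref{eq:meanflow} and \eqref{eq:dirichlet} give
$\sum_i\E(f^\top DM(\cI_{c,i}))^2\le2n\ell T$. There are between $n/2$ and $n$ windows. The
Cauchy--Schwarz inequality now shows that
\[
S_c\ge P_{jj'}\,n\bigl(T/2-x_j-\sqrt{2\ell T}\bigr)\ge nv_c/4 .
\]
Next, the minimality of $w_c$ and the inequality $P^\top x=x-\bar Z\le x$ give
\[
\sum_cD_{jc}^2v_c\le\Delta_0+g(L+128\ell)+16x_j .
\]
Since $\sum_jh_j\sqrt{x_j}\le(\|h\|_1\,h^\top x)^{1/2}$, the last sum in the lemma is at most
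\[
2V+\|h\|_1\sqrt{g(L+128\ell)}+\sqrt{32\,\ell\|h\|_1V}\le C\sqrt L\,(V+\Gamma).
\]

\emph{Case (iii).} Let $w_c$ be the smallest integer with $v_c\ge L$, so that
$w_c\Delta_0\le\Delta_0+NL\le n\Delta_0/2$. By the definition of $\kappa$ we have
$\Lambda_c(\cI_{c,i})\le\kappa v_c$, and so
$\kappa\min\{\Lambda_c(\cI_{c,i}),v_c\}\ge\Lambda_c(\cI_{c,i})$. Each time in
$(w_c\Delta_0,(n-w_c)\Delta_0]$ lies in exactly $w_c$ windows, and all rates are at most $1$. Using
\eqref{eq:meanflow} and $\nu_cn\Delta_0\ge N^4/\eta^2$, we get
\[
\kappa S_c\ge w_c\bigl(\nu_cn\Delta_0-2N^3/\eta-2w_c\Delta_0\bigr)\ge nv_c/2 .
\]
Finally, $\sum_cD_{jc}^2v_c\le\Delta_0+gL$, and the last assertion follows from Lemma \ref{lem:crude}.
\end{proof}

\subsection{Response Kernels}
Let $\xi=(\xi_i)$ be square-integrable random variables that vanish unless $1\le i\le n+1$. Define
their \emph{response kernel} and their \emph{size} by
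\[
\hat\xi_c(s)=\frac1{S_c}\sum_i\E[\xi_{i+s}\,\psi_{c,i}],\qquad
\sm(\xi)=\frac1n\sum_i\bigl(\E|\xi_i|+N^{-60}\|\xi_i\|_2\bigr).
\]
The next lemma is the key estimate. Up to a negligible term, it bounds the response by a \emph{first}
moment, which is all that a linear cost or a capacity constraint controls.

\begin{lemma}\label{lem:level}
We have $\kn{\hat\xi}\le q\,\sm(\xi)/12$.
\end{lemma}

\begin{proof}
Let $f$ be a kernel with $|f|_2=1$. Then
\[
\Delta_0\sum_{c,s}\nu_cf_c(s)\hat\xi_c(s)=\frac1n\sum_k\E[\xi_k\Theta_k],\qquad
\Theta_k=\sum_c\frac{n\nu_c\Delta_0}{S_c}\sum_sf_c(s)\,\psi_{c,k-s}.
\]
By Lemma \ref{lem:windows}, $n\nu_c\Delta_0/S_c\le4\kappa_0/w_c$. At each time, at most $w_c$ of the
indicators $\phi_{c,k-s}$ are nonzero. So the integrand $\phi_c$ of $\Theta_k$ against $dM_c$ satisfies
\[
\phi_c(t)^2\le\frac{16\kappa_0^2}{w_c}\sum_sf_c(s)^2\,\phi_{c,k-s}(t).
\]
Since $\int\phi_{c,i}\,d\Lambda_c\le v_c$, the predictable variation of $\Theta_k$ is at most
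$16\kappa_0^2|f|_2^2=16\kappa_0^2$. In the queueing model we also have
$\phi_c^2\le16\kappa_0^2/v_c\le16\kappa_0^2/L$. Thus $\Theta_k$ is $4\kappa_0\sqrt L$-tame. Applying
Lemma \ref{lem:tame} and taking the supremum over $f$ gives $|\hat\xi|_2\le8\kappa_0\sqrt L\,\sm(\xi)$.

In the queueing model each $\psi_{c,i}$ is $v_c$-tame, because $v_c\ge L$. Lemma \ref{lem:tame} then
gives $|\hat\xi_c(s)|\le2v_cn\,\sm(\xi)/S_c\le8\kappa_0\sm(\xi)$. In both models it follows that
$\kn{\hat\xi}\le16\kappa_0L\sqrt q\,\sm(\xi)=0.08\,q\,\sm(\xi)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}

\emph{Step 1: the nominal action.} Let $\bar U=\frac1n\sum_i\E U_i\in\Delta_0\cA$. By
\eqref{eq:refdyn}, \eqref{eq:refcost} and Lemma \ref{lem:crude},
\begin{equation}\label{eq:meandrift}
\gamma\Delta_0+G\bar U=\frac{\E Z_n}{n},\qquad 0\le\E Z_n\le\frac{2N^2}{\eta}\,\one .
\end{equation}
Since $\eta_0\Delta_0=1/(4N^{13}\eta)$, this gives $0\le\gamma+G\bar U/\Delta_0\le\eta_0\one$. Define
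\[
\bar a=\Bigl(1-\frac1N\Bigr)\frac{\bar U}{\Delta_0}+\frac1N\,a^0\in\cA .
\]
Then $\gamma+G\bar a\le(\eta_0-\eta/N)\one\le-2\eta_0\one$. In the queueing model,
$r(\bar U/\Delta_0)\le\theta$ by \eqref{eq:meandrift}, and $r(a^0)/N\le\one/N\le\theta$. So
\eqref{eq:P1} holds.

\emph{Step 2: truncation.} Let $\iota_i=\Delta_0b-HU_i\ge0$ be the vector of slacks in period $i$, and
let $\bar\iota=\Delta_0b-H\bar U$ be the average of their means. Let $\tau$ be the first $i\le n$ for
which $\iota_{ik}>N^{56}\,\bar\iota_k$ in some row $k$, with $\tau=n+1$ if there is none. Rows with
$\bar\iota_k=0$ have zero slack almost surely, so Markov's inequality gives
\[
\pr(\tau\le n)\le Nn/N^{56}=N^{-38}.
\]
Set $\omega_i=0$ for $i>n$ and $\tilde Z_0=0$. For $i\ge1$, define
\begin{equation}\label{eq:tilde}
\tilde Z_i=Z_i\,\ind\{i<\tau\},\qquad \tilde U_i=(U_i-\bar U)\,\ind\{i<\tau\},\qquad
\tilde Y_i=\tilde Z_i-\tilde Z_{i-1}-G\tilde U_i-D\omega_i .
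\end{equation}
These sequences are adapted. The first two vanish for $i>n$, and the third vanishes for $i>n+1$. We
bound the sizes of their coordinates.

First, $H\tilde U_i=(\bar\iota-\iota_i)\ind\{i<\tau\}$, whose $k$th coordinate is bounded in absolute
value by $N^{56}\bar\iota_k$. Hence
\begin{equation}\label{eq:mU}
\sm((H\tilde U)_k)\le2\bar\iota_k+N^{-4}\bar\iota_k\le3\bar\iota_k .
\end{equation}
Second, by \eqref{eq:refcost} and Lemma \ref{lem:crude},
\begin{equation}\label{eq:mZ}
\sum_jh_j\,\sm(\tilde Z_{\cdot j})\le2V+N^{-37}/\eta\le3V .
\end{equation}
Third, \eqref{eq:refdyn} and \eqref{eq:meandrift} show that $\tilde Y_i=\E Z_n/n$ for $i<\tau$, while
$\tilde Y_i=-Z_{\tau-1}\ind\{i=\tau\}-D\omega_i$ for $i\ge\tau$. Therefore
\[
\sum_i|\tilde Y_{ij}|\le\E Z_{nj}+Z_{nj}
+\ind\{\tau\le n\}\Bigl(\max_iZ_{ij}+\sum_i|(D\omega_i)_j|\Bigr).
\]
The bracket has $L^2$ norm at most $N^{22}/\eta+n\sqrt{\Delta_0}\le2N^{22}/\eta$. By the
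Cauchy--Schwarz inequality, the right side has mean at most $(4N^2+2N^3)/\eta$. Its $L^2$ norm is at
most $4N^{22}/\eta$. It follows that
\begin{equation}\label{eq:mY}
\sm(\tilde Y_{\cdot j})\le4N^{-14}/\eta\le\eta_0\Delta_0 .
\end{equation}

\emph{Step 3: the response satisfies the state equation.} Let $\hat z$, $u$ and $y$ be the response
kernels of $\tilde Z$, $\tilde U$ and $\tilde Y$. By the orthogonality of the channels, the response
kernel of $(D\omega_i)$ is $D_c\pi_c(s)$, where
\[
\pi_c(s)=\frac1{S_c}\sum_i\E\int_{(i+s-1)\Delta_0}^{(i+s)\Delta_0}\phi_{c,i}\,d\Lambda_c .
\]
The numbers $\pi_c(s)$ are nonnegative, vanish for $s\ge w_c$, and sum to one. Taking response kernels
in \eqref{eq:tilde} gives
\[
\hat z_c(s)-\hat z_c(s-1)=Gu_c(s)+y_c(s)+D_c\pi_c(s),\qquad 0\le s\le n .
\]
Here $\hat z_c(-1)=S_c^{-1}\sum_i\E[\tilde Z_{i-1}\psi_{c,i}]=0$, because $\tilde Z_{i-1}$ is known when
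the window $\cI_{c,i}$ opens. Also $\hat z_c(n)=0$, because $\tilde Z_i=0$ for $i>n$. Hence
\eqref{eq:P2} holds with
\[
z_c(s)=\hat z_c(s)+z'_c(s),\qquad z'_c(s)=D_c\Bigl(1-\sum_{s'=0}^s\pi_c(s')\Bigr).
\]

\emph{Step 4: margins and cost.} Lemma \ref{lem:level}, \eqref{eq:mU} and \eqref{eq:mY} give
\[
3\kn{(Hu)_k}\le\tfrac34\,q\,\bar\iota_k\le\bigl(1-\tfrac1N\bigr)q\,\bar\iota_k\le\Delta(b-H\bar a)_k,
\qquad 3\kn{y_j}\le\tfrac14\,q\,\eta_0\Delta_0\le\eta_0\Delta .
\]
This is \eqref{eq:P3} with the factor $3$. The kernel $z'_c(s)$ vanishes for $s\ge w_c$, so
$|z'_j|_2^2\le\sum_cD_{jc}^2v_c$. In the queueing model, also $|z'_j|_\infty\le1$. By
Lemma \ref{lem:level}, \eqref{eq:mZ} and Lemma \ref{lem:windows},
\[
\sum_jh_j\kn{z_j}\le\frac{qV}{4}
+400\,L^{3/2}\kappa_0\sum_jh_j\Bigl(\sum_cD_{jc}^2v_c\Bigr)^{1/2}+\ind_Q\,L\|h\|_1\le CL^2\cV .
\]
This proves Proposition \ref{prop:lower}. \qed

\section{Conclusion}\label{sec:concl}
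We showed that linear holding costs can be minimized within a factor $O(\log^2N)$ in polynomial time,
uniformly in the load. This holds for Brownian control problems in the orthant and, up to a
load-independent additive term, for open Markovian multiclass networks. The algorithm never
represents a value function. It relies on the fact that the linear response of an optimal policy,
slowed down by a polylogarithmic factor, is itself a good policy.

Several questions remain. We do not know whether a constant factor is attainable in polynomial time,
and we have no hardness result under Assumption \ref{as:N}. It is also open whether $\Gamma$ can be
removed for all networks. Finally, our queueing model lets the controller choose servers but not
routes. With controlled routing the intensities $\nu_c$ would depend on $\bar a$, and the planning
program would no longer be convex.

\begin{thebibliography}{99}\small
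\bibitem{AGHS26} B. Ata, J. Guang, J. M. Harrison and N. Si (2026). Diffusion-based policies for
dynamic control of stochastic processing networks. arXiv:2608.14289.
\bibitem{AHS24} B. Ata, J. M. Harrison and N. Si (2024). Singular control of (reflected) Brownian
motion: A computational method suitable for queueing applications. \emph{Queueing Systems},
108:215--251.
\bibitem{AHS25} B. Ata, J. M. Harrison and N. Si (2025). Drift control of high-dimensional reflected
Brownian motion: A computational method based on neural networks. \emph{Stochastic Systems},
15:111--146.
\bibitem{AK05} B. Ata and S. Kumar (2005). Heavy traffic analysis of open processing networks with
complete resource pooling: Asymptotic optimality of discrete review policies. \emph{Annals of Applied
Probability}, 15:331--391.
\bibitem{BW01} S. L. Bell and R. J. Williams (2001). Dynamic scheduling of a system with two parallel
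servers in heavy traffic with resource pooling: Asymptotic optimality of a threshold policy.
\emph{Annals of Applied Probability}, 11:608--649.
\bibitem{BGGN04} A. Ben-Tal, A. Goryashko, E. Guslitzer and A. Nemirovski (2004). Adjustable robust
solutions of uncertain linear programs. \emph{Mathematical Programming}, 99:351--376.
\bibitem{BN01} A. Ben-Tal and A. Nemirovski (2001). On polyhedral approximations of the second-order
cone. \emph{Mathematics of Operations Research}, 26:193--205.
\bibitem{BPT94} D. Bertsimas, I. C. Paschalidis and J. N. Tsitsiklis (1994). Optimization of multiclass
queueing networks: Polyhedral and nonlinear characterizations of achievable performance. \emph{Annals
of Applied Probability}, 4:43--75.
\bibitem{BG12} A. Budhiraja and A. P. Ghosh (2012). Controlled stochastic networks in heavy traffic:
Convergence of value functions. \emph{Annals of Applied Probability}, 22:734--791.
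\bibitem{CCG25} S. Cetin, Y. Chen and D. A. Goldberg (2025). Online stochastic packing and
combinatorial allocation with general correlations. arXiv:2508.13458.
\bibitem{DL08} J. G. Dai and W. Lin (2008). Asymptotic optimality of maximum pressure policies in
stochastic processing networks. \emph{Annals of Applied Probability}, 18:2239--2299.
\bibitem{EG21} O. El Housni and V. Goyal (2021). On the optimality of affine policies for budgeted
uncertainty sets. \emph{Mathematics of Operations Research}, 46:674--711.
\bibitem{GN01} K. D. Glazebrook and J. Ni\~no-Mora (2001). Parallel scheduling of multiclass $M/M/m$
queues: Approximate and heavy-traffic optimization of achievable performance. \emph{Operations
Research}, 49:609--623.
\bibitem{GKM06} P. J. Goulart, E. C. Kerrigan and J. M. Maciejowski (2006). Optimization over state
feedback policies for robust control with constraints. \emph{Automatica}, 42:523--533.
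\bibitem{GKH98} S. C. Graves, D. B. Kletter and W. B. Hetzel (1998). A dynamic model for requirements
planning with application to supply chain optimization. \emph{Operations Research}, 46:S35--S49.
\bibitem{H88} J. M. Harrison (1988). Brownian models of queueing networks with heterogeneous customer
populations. In \emph{Stochastic Differential Systems, Stochastic Control Theory and Applications}.
Springer.
\bibitem{H96} J. M. Harrison (1996). The BIGSTEP approach to flow management in stochastic processing
networks. In \emph{Stochastic Networks: Theory and Applications}. Oxford University Press.
\bibitem{H00} J. M. Harrison (2000). Brownian models of open processing networks: Canonical
representation of workload. \emph{Annals of Applied Probability}, 10:75--103.
\bibitem{HJK22} M. Hutzenthaler, A. Jentzen and T. Kruse (2022). Overcoming the curse of dimensionality
in the numerical approximation of parabolic partial differential equations with gradient-dependent
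nonlinearities. \emph{Foundations of Computational Mathematics}, 22:905--966.
\bibitem{HN25} M. Hutzenthaler and T. A. Nguyen (2025). Full history recursive multilevel Picard
approximations suffer from the curse of dimensionality for the Hamilton--Jacobi--Bellman equation of a
stochastic control problem. arXiv:2506.23969.
\bibitem{K62} J. F. C. Kingman (1962). Some inequalities for the queue $GI/G/1$. \emph{Biometrika},
49:315--324.
\bibitem{Ko21} B. Kocuk (2021). Rational polyhedral outer-approximations of the second-order cone.
\emph{Discrete Optimization}, 40:100643.
\bibitem{KWG11} D. Kuhn, W. Wiesemann and A. Georghiou (2011). Primal and dual linear decision rules in
stochastic and robust optimization. \emph{Mathematical Programming}, 130:177--209.
\bibitem{KK94} S. Kumar and P. R. Kumar (1994). Performance bounds for queueing networks and scheduling
policies. \emph{IEEE Transactions on Automatic Control}, 39:1600--1611.
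\bibitem{MS16} S. T. Maguluri and R. Srikant (2016). Heavy traffic queue length behavior in a switch
under the MaxWeight algorithm. \emph{Stochastic Systems}, 6:211--250.
\bibitem{OD14} R. O'Donnell (2014). \emph{Analysis of Boolean Functions}. Cambridge University Press.
\bibitem{PT99} C. H. Papadimitriou and J. N. Tsitsiklis (1999). The complexity of optimal queuing
network control. \emph{Mathematics of Operations Research}, 24:293--305.
\bibitem{PW16} V. Pesic and R. J. Williams (2016). Dynamic scheduling for parallel server systems in
heavy traffic: Graphical structure, decoupled workload matrix and some sufficient conditions for
solvability of the Brownian control problem. \emph{Stochastic Systems}, 6:26--89.
\bibitem{P89} G. Pisier (1989). \emph{The Volume of Convex Bodies and Banach Space Geometry}. Cambridge
University Press.
\bibitem{SWZ14} D. Shah, N. S. Walton and Y. Zhong (2014). Optimal queue-size scaling in switched
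networks. \emph{Annals of Applied Probability}, 24:2207--2245.
\bibitem{SW86} G. R. Shorack and J. A. Wellner (1986). \emph{Empirical Processes with Applications to
Statistics}. Wiley.
\bibitem{S04} A. L. Stolyar (2004). MaxWeight scheduling in a generalized switch: State space collapse
and workload minimization in heavy traffic. \emph{Annals of Applied Probability}, 14:1--53.
\bibitem{TE92} L. Tassiulas and A. Ephremides (1992). Stability properties of constrained queueing
systems and scheduling policies for maximum throughput in multihop radio networks. \emph{IEEE
Transactions on Automatic Control}, 37:1936--1948.
\bibitem{Z25} Y. Zhong (2025). Multilevel Picard scheme for solving high-dimensional drift control
problems with state constraints. arXiv:2510.21607.
\end{thebibliography}

\appendix
\section{Proofs for Section \ref{sec:tech}}\label{app}

\subsection{Proof of Lemma \ref{lem:tame}}
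We use Bernstein's inequality for martingales \cite[Appendix B]{SW86}. If a martingale starts at zero,
has predictable variation at most $v$, and has jumps of absolute size at most $\rho$, then its absolute
value ever reaches $x>0$ with probability at most $2\exp(-x^2/(2v+2\rho x/3))$.

The case $\beta=0$ is trivial. Otherwise we apply the inequality conditionally on $\cF_{t_0}$, with
$v=\beta^2/L$ and $\rho=\beta/L$; note that two channels never jump together. For $x\ge2$ we get
$\pr(\Theta^*\ge x\beta\mid\cF_{t_0})\le2e^{-Lx/2}$. This gives the first claim, and also
\[
\E\bigl[((\Theta^*-2\beta)^+)^2\mid\cF_{t_0}\bigr]\le4\beta^2e^{-L}\int_0^\infty xe^{-Lx/2}\,dx
=\frac{16\beta^2e^{-L}}{L^2}\le N^{-120}\beta^2 .
\]
The last claim follows from $|\Theta|\le2\beta+(\Theta^*-2\beta)^+$ and the Cauchy--Schwarz
inequality. \qed

\subsection{Proof of Lemma \ref{lem:plan}}
Let $\hat Z_j(t)=\sup_{s\le t}(X_j(t)-X_j(s))$. In the Brownian model, $Z=\hat Z$ by definition. In the
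queueing model, withdrawing effort from empty buffers keeps the action in $\cA$, since $A\ge0$. At a
real or fictitious movement $c$, the vector $\hat Z$ changes to $(\hat Z+D_c)^+$. A real movement
changes $Z$ to $Z+D_c$, and so it preserves $Z\le\hat Z$. A fictitious movement leaves $Z$ unchanged,
and it can lower $\hat Z$ only in a coordinate where $Z$ is zero. \qed

\subsection{Proof of Lemma \ref{lem:crude}}
Execute the constant plan $a^0$. Each $X_j$ has drift at most $-\eta$. It is either a Brownian motion
with variance at most $1$, or the difference of two independent Poisson processes with total rate at
most $1$. In both cases its reflection has mean at most $1/\eta$ at all times. Hence $V\le N/\eta$.

By linear programming duality, there is a probability vector $p$ with $p^\top(\gamma+Ga)\ge-\eta$ for
all $a\in\cA$. Let $\varsigma=\sum_c\nu_c(p^\top D_c)^2$. In the Brownian model, $\varsigma\ge N^{-2}$.
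In the queueing model, some $p_j$ is at least $1/d$, and a path of at most $d$ channels leads from $j$
to the outside. The Cauchy--Schwarz inequality along this path gives
$\varsigma\ge p_j^2/(Nd)\ge N^{-4}$. Consider any policy with $J<\infty$. Since
$p^\top Z\le Nh^\top Z$, the long-run average of $\E\,p^\top Z$ is at most $NJ$. It suffices to show
that $NJ\ge\varsigma/(2\eta)$.

In the Brownian model, $p^\top Z(t)\ge\sup_{s\le t}[p^\top\sigma(M(t)-M(s))-\eta(t-s)]$, and the mean of
the right side tends to $\varsigma/(2\eta)$.

In the queueing model, $\E\|Z(t)\|_1$ is Lipschitz in $t$ and has bounded time averages, so it is
$o(t)$. By \eqref{eq:flow}, the time average of $\E\,r(a(t))$ tends to $\theta$, and thus
$\E\Lambda_c(t)/t\to\nu_c$. Because $r_j(a(t))\le\kappa\theta_jZ_j(t-)$, this already gives
$\kappa J\ge\|h\|_1$. For $B>0$, let $F(x)=x^2$ on $[0,B+1]$, and continue $F$ linearly with the same
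slope. Then $F$ is convex and $0\le F'(x)\le2x$. Let $\dot\Lambda_c$ be the current rate of channel
$c$. Since $|p^\top D_c|\le1$ and $\sum_c\dot\Lambda_c\le1$, the drift of $F(p^\top Z)$ at
$x=p^\top Z$ is at least
\[
-2\eta x+\ind\{x\le B\}\sum_c\dot\Lambda_c\,(p^\top D_c)^2
\ \ge\ \sum_c\dot\Lambda_c\,(p^\top D_c)^2-(2\eta+1/B)\,x .
\]
As $\E F(p^\top Z(t))=o(t)$, averaging over time gives $(2\eta+1/B)NJ\ge\varsigma$. Now let
$B\to\infty$. \qed

\subsection{Proof of Lemma \ref{lem:ref}}
Let $\alpha_i=1/n+\ind\{i=n\}$, so that $\sum_i\alpha_i=2$, and let
$\Xi=\sum_{i=1}^n\alpha_ih^\top Z_i$. In each model we minimize $\E\Xi$. We show that the minimum
$W_0(z)$ is nondecreasing in the initial state $z$, and that $\mathrm{Var}(\Xi)\le4N^2n\Delta_0$ under
an optimal policy.

\emph{Brownian model.} Let $W_n=0$, and define backward in $i$
\[
\Psi_i(v)=\min\{\alpha_ih^\top z+W_i(z):z\ge0,\ z\in v+\Delta_0(\gamma+G\cA)\},\qquad
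W_{i-1}(z)=\E\Psi_i(z+\sigma\omega_i).
\]
Because of the pushing activities, the feasible set is a nonempty polyhedron that shrinks as $v$
increases. If $z$ is feasible for $v$ and $v'\ge0$, then $z+v'$ is feasible for $v+v'$. Backward
induction gives
\[
0\le\Psi_i(v+v')-\Psi_i(v)\le(\alpha_i+\dots+\alpha_n)\,h^\top v'\le2h^\top v' .
\]
The minimum is attained, since $h>0$ and $W_i$ is continuous and nonnegative. Let $Z_i$ be a
measurable minimizer at $v=Z_{i-1}+\sigma\omega_i$. Then
\[
\Xi-W_0(0)=\sum_{i=1}^n\bigl[\Psi_i(Z_{i-1}+\sigma\omega_i)-W_{i-1}(Z_{i-1})\bigr]
\]
is a sum of martingale differences. Each has variance at most
$\E(2h^\top|\sigma\omega_i|)^2\le4N^2\Delta_0$. In particular, the $Z_i$ are square-integrable. The set
of $U_i\in\Delta_0\cA$ that satisfy \eqref{eq:refdyn} is a nonempty polyhedron in the orthant, and we
choose a vertex of it by a fixed rule. This vertex is one of finitely many affine functions of
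$(Z_i,Z_{i-1},\omega_i)$, so it is square-integrable.

\emph{Queueing model.} Let $W(t,z)$ be the minimal expected part of $\Xi$ that accrues after time $t$,
starting from state $z$, and let $W_0=W(0,\cdot)$. The rates are bounded. Between review times, the
dynamic programming equation is therefore an ordinary differential equation with a Lipschitz right
side, in the space of functions of linear growth. Its solution is $W$, and choosing a minimizing action
gives an optimal Markov policy. We have
\[
0\le W(t,z+e_j)-W(t,z)\le2h_j .
\]
The upper bound holds because the extra job can be ignored. The lower bound holds because a policy for
$z+e_j$ can be imitated from $z$ by simulating the extra job. Under the optimal policy, the cost
accrued up to time $t$ plus $W(t,Z(t))$ is a martingale. It is a compensated sum of jumps, which occur
at rate at most $1$ and have size at most $2$. Hence $\mathrm{Var}(\Xi)\le4n\Delta_0$.

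\emph{Conclusion.} For any admissible policy and any $t\ge0$, dynamic programming and monotonicity give
\[
\sum_{i=1}^n\alpha_i\,\E\,h^\top Z(t+i\Delta_0)\ge\E W_0(Z(t))\ge W_0(0).
\]
Averaging over $t$ shows that $\E\Xi=W_0(0)\le2V$, which proves the first two bounds in
\eqref{eq:refcost}. By Lemma \ref{lem:crude}, $\|\Xi\|_2\le2V+2N\sqrt{n\Delta_0}\le N^4/\eta$. The
third bound follows from $\max_iZ_{ij}\le Nn\,\Xi$. \qed

\end{document}
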